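\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Expanding waves in the FitzHugh-Nagumo system]
{On the validity of the curvature-speed law for expanding waves in the
multidimensional FitzHugh-Nagumo system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35K57, 35B40, 35B25, 35C07}
\keywords{Excitable media, FitzHugh-Nagumo system, travelling pulse,
eternal solution, logarithmic shift}

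\begin{document}

\begin{abstract}
A localized stimulus in an excitable medium is expected to produce a
single expanding wave, which has the profile of a travelling pulse and
is slowed down in proportion to its curvature. We prove this for the
FitzHugh-Nagumo system with slow recovery, in every dimension $N\geq2$
and without any symmetry of the stimulus. For each fixed small value of
the recovery rate, the solution converges uniformly as $t\to\infty$ to a
pulse located at $|x|=ct-k\ln t+\theta(x/|x|)$. The proof combines bounds
on the thickness of the transition layers with rigidity properties of
eternal solutions of the scalar bistable equation.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is concerned with the large time behavior of the solution
$Z=(u,v)$ of the FitzHugh-Nagumo system
\[
({\rm FHN}^\ep)\quad
\begin{cases}
u_t=\Delta u+f(u)-v &\text{in }\R^N\times(0,\infty)\\
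v_t=\ep(u-\gamma v) &\text{in }\R^N\times(0,\infty)\\
u(x,0)=u_0(x),\quad v(x,0)=0 &\text{in }\R^N,
\end{cases}
\]
where $N\geq2$, $f$ is a bistable cubic, $u_0$ is a compactly supported
stimulus and $\ep>0$ is small.

This system is the standard model of an excitable medium. Simulations
show that a strong enough stimulus creates an excited region bounded by
a sharp \emph{front}. Later the center of this region recovers and a
second layer, the \emph{back}, is born. The two layers then travel
outwards together as a ring. The formal theory of such waves \cite{TK}
rests on two assertions: the cross-section of the ring is the
one-dimensional travelling pulse, and its speed is an affine function of
its curvature.

For scalar equations the corresponding statements are theorems, and
their proofs depend on the comparison principle. No such principle holds
for $({\rm FHN}^\ep)$. Stability theory applies only to solutions that
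start near a pulse, and singular limits describe only times of order
$1/\ep$. To our knowledge it has remained open whether the wave created
by a localized stimulus in $\R^N$ persists for all time and has the
predicted form. We prove that it does.

Our starting point is an idea of Alfaro and Matano \cite{AM}. They
observed that, once a layer is known to have bounded thickness in the
stretched variables, its limits are eternal solutions of a scalar
equation, so that a Liouville theorem determines its profile. They used
this for balanced nonlinearities, on a time interval on which a smooth
limit interface exists. We use it to restore the structure of the two
layers at every instant of an infinite time interval.

\subsection{Notation and assumptions}\label{ss:ass}

Let $f(u)=u(1-u)(u-a)$ with $0<a<1/2$. Its critical points are
$0<u_m<u_M$, with critical values $v_m<0<v_M$, and $u_I=(1+a)/3$ is its
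inflection point. For $\beta\in[v_m,v_M]$ we denote the roots of
$f=\beta$ by $h_-(\beta)\le h_0(\beta)\le h_+(\beta)$. If
$v_m<\beta<v_M$, the equation
\[
({\rm E}_\beta)\qquad w_t=\Delta w+f(w)-\beta
\]
has planar fronts $U_\beta(x\cdot e-c(\beta)t)$, $e\in\Sp$. Here
$U_\beta$ decreases from $h_+(\beta)$ to $h_-(\beta)$, $U_\beta(0)=u_I$,
and the speed $c(\beta)=3(u_I-h_0(\beta))/\sqrt2$ decreases with $\beta$.
We write $U=U_0$ and $c_0=c(0)>0$.

Put $v^*=2f(u_I)\in(0,v_M)$. The first equation of $({\rm FHN}^\ep)$ is
invariant under
\begin{equation}\label{sym}
(u,v)\mapsto(\hat u,\hat v):=(2u_I-u,\ v^*-v),
\end{equation}
which exchanges the branches $h_+$ and $h_-$. In particular
$c(v^*)=-c_0$.

We assume that
\begin{equation}\label{gamma}
\gamma>0,\qquad g_M:=u_M-\gamma v_M>0 .
\end{equation}
This covers every $\gamma>0$ for which $(0,0)$ is the only constant
equilibrium. The solution of $V'=h_+(V)-\gamma V$, $V(0)=0$, then
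increases, and it reaches $v^*$ and $v_M$ at finite times $A_*<A_M$. We
set $\ell=c_0A_*$.

The stimulus $u_0:\R^N\to[0,1]$ is continuous, compactly supported and
\emph{above threshold}. By this we mean that the solution $\bar u$ of
$({\rm E}_0)$ with initial datum $u_0$ satisfies
\begin{equation}\label{ignite}
\bar u(\cdot,t)\to1\quad\text{locally uniformly as }t\to\infty .
\end{equation}
This holds, for example, if $u_0\geq\sigma>a$ on a large enough ball
\cite{AW}. We stress that $u_0$ is independent of $\ep$, and that its
support need not be radial, convex or connected.

A \emph{travelling pulse} is a pair $(\Phi,c)$, with $c>0$ and
$\Phi=(\Phi_1,\Phi_2)\not\equiv0$, such that
\begin{equation}\label{pulse}
\Phi_1''+c\Phi_1'+f(\Phi_1)-\Phi_2=0,\quad
c\Phi_2'+\ep(\Phi_1-\gamma\Phi_2)=0,\quad \Phi(\pm\infty)=0 .
\end{equation}
We write $\omega=x/|x|$, $\partial_r=\omega\cdot\nabla$, and
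$\nabla_\omega$, $\Delta_\omega$ for the gradient and the Laplacian on
$\Sp$. The letter $\Omega$ stands for any of the fields
$x_i\partial_j-x_j\partial_i$, $i<j$, so that
$\Delta_\omega=\sum\Omega^2$.

\begin{remark}[Uniform bounds and limits]\label{rem:bounds}
By the method of invariant rectangles \cite{RS}, $Z$ is global and
bounded uniformly in $\ep$. Parabolic estimates for $u$ and for $u_t$
show that $u,\nabla u,u_t,\nabla u_t$ are bounded and H\"older continuous
for $t\geq1$, uniformly in $\ep$. Moreover $|\nabla v|\le C$ and
$|v_t|\le C\ep$. Let $\ep_k\to0$ and $X_k=(x_k,t_k)$ with
$t_k\to\infty$. Then a subsequence of $Z(X_k+\cdot)$ converges locally
uniformly to a pair $(w,\beta(x))$, where $w$ is an eternal solution of
$w_t=\Delta w+f(w)-\beta(x)$. The derivatives of $u$ listed above
converge too. We call $w$ a \emph{limit at $X_k$}.
\end{remark}

\subsection{Known results on pulses and expanding fronts}

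For the scalar equation $({\rm E}_0)$, Aronson and Weinberger \cite{AW}
found the spreading speed. Jones \cite{J1} showed by reflection that the
level sets become round, and Uchiyama \cite{U} obtained the logarithmic
delay. The angle-dependent shift was studied by Yagisita \cite{Yag},
Roussier \cite{Ro}, and Roquejoffre and Roussier-Michon \cite{RR}.

For the system, fast pulses, whose speed tends to $c_0$ as $\ep\to0$,
were constructed by Hastings \cite{Ha} and Carpenter \cite{Ca}. Their
local stability on the line is due to Jones \cite{J2} and Yanagida
\cite{Yan}. Wright \cite{W} proved the stability of two well separated
stable pulses moving apart. In several dimensions, the stability of
planar pulses was studied by Tsujikawa et al.\ \cite{T}, and that of
pulses on cylindrical surfaces by Talidou, Burchard and Sigal
\cite{TBS}. All these results concern perturbations of waves that are
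already formed. For singular limits of systems of FitzHugh-Nagumo type
on bounded time intervals we refer to \cite{SS,AHM,AM}, and for the
global dynamics of a one-dimensional limit model to \cite{CNW}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}

Let us first recall the formal computation. If we insert
$Z\approx\Phi(|x|-\rho(t))$ into $({\rm FHN}^\ep)$, we find \eqref{pulse}
with $c$ replaced by $\rho'$, and with an additional term
$(N-1)\Phi_1'/\rho$ in the first equation. A solvability condition gives
the curvature-speed law
\[
\rho'\approx c-D\,\frac{N-1}{\rho}.
\]
In the scalar case $D=1$. Here $D$ depends on $\ep$, because $v$ does not
diffuse. Since $\rho\sim ct$, the curvature produces a logarithmic delay.
Diffusion along the wave acts through $\rho^{-2}\Delta_\omega$, whose
coefficient is integrable in time. One therefore expects the wave to keep
a bounded trace of the shape of the stimulus.

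\begin{theorem}[Validity for expanding waves]\label{th}
Let $N\geq2$ and let the assumptions of subsection \ref{ss:ass} hold.
There are $\ep_0,t_0>0$ such that the following hold for each
$\ep\in(0,\ep_0)$.
\begin{enumerate}
\item[{\rm (i)}] For $t\geq t_0$, the number
$\rho(\omega,t):=\max\{r>0:u(r\omega,t)=u_I\}$ is well defined. The
function $\rho$ is $C^1$, and $|\nabla_\omega\rho|$ is bounded
independently of $t$ and $\ep$.
\item[{\rm (ii)}] There is a travelling pulse $(\Phi,c_\ep)$, with
$c_\ep\to c_0$ as $\ep\to0$, such that
\[
\sup_{x\neq0}\big|Z(x,t)-\Phi\big(|x|-\rho(x/|x|,t)\big)\big|
=\cO(t^{-1})\quad\text{as }t\to\infty.
\]
\item[{\rm (iii)}] There are a constant $D_\ep=1+\cO(\ep)$ and a function
$\theta\in C^1(\Sp)$ such that
\[
\rho_t=c_\ep-D_\ep\frac{N-1}{\rho}+\cO(t^{-3/2})
\]
uniformly in $\omega$, and
\[
\sup_{x\ne0}\Big|Z(x,t)-\Phi\Big(|x|-c_\ep t
+\frac{(N-1)D_\ep}{c_\ep}\ln t-\theta\Big(\frac{x}{|x|}\Big)\Big)\Big|
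=\cO(t^{-1/2}).
\]
\end{enumerate}
\end{theorem}

In these estimates $\ep$ is fixed while $t\to\infty$, and the constants
in $\cO(t^{-j})$ depend on $\ep$. In particular the wave never breaks up,
and the medium behind it returns to rest. The pulse is obtained in the
course of the proof; we use none of the known results on pulses.

The number $\ep_0$ depends on $u_0$. We do not treat the case $\gamma=0$,
nor recovery rates that are not small.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main results}

The proof is a continuation argument built on three facts:
\begin{quote}
\begin{itemize}
\item[(a)] \emph{while the angular derivatives stay bounded at the front,
the solution has two layers of bounded thickness, whose limits are
rigid eternal solutions (subsections \ref{ss:front}--\ref{ss:back});}
\item[(b)] \emph{along such a solution, perturbations of the back are
controlled by those of the front (subsection \ref{ss:lin});}
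\item[(c)] \emph{perturbations of the front follow a heat equation on
$\Sp$, which keeps the angular derivatives bounded (subsection
\ref{ss:i}).}
\end{itemize}
\end{quote}

We fix the levels $\sigma_-=u_m/2$ and $\sigma_+=2u_I-\sigma_-$, so that
$u_M<\sigma_+<h_+(v^*)$. We also fix $\Lambda$ with $U(\Lambda)<\sigma_-$
and $U(-\Lambda)>\sigma_+$, and a compact interval
$J\subset(\sigma_-,\sigma_+)$, centered at $u_I$, whose interior contains
$[u_m,u_M]$. Thus $f'\le-m_0<0$ outside $J$.

\subsection{Eternal solutions of the scalar equation}

We quote three classical results. In this subsection each statement has
a mirror image under \eqref{sym}, which we use freely.

\begin{lemma}\label{lem:quote}
Let $v_m<\beta<v_M$ and $\sigma>h_0(\beta)$. Let $w$ be a supersolution of
$({\rm E}_\beta)$ for $t\geq0$, with $|w|\le M$.
\begin{enumerate}
\item[{\rm (a)}] {\rm (Fife and McLeod \cite{FM})} If $w(x,0)\geq\sigma$
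for $x\cdot e\le0$, then
\[
w\geq U_\beta(x\cdot e-c(\beta)t+C)-Ce^{-t/C},\qquad C=C(\beta,\sigma,M).
\]
\item[{\rm (b)}] {\rm (Aronson and Weinberger \cite{AW})} If $c(\beta)>0$
and $w(\cdot,0)\geq\sigma$ on a ball of radius $R(\beta,\sigma,M)$, then
$\liminf_{t\to\infty}w\geq h_+(\beta)$ locally uniformly.
\item[{\rm (c)}] {\rm (Berestycki and Hamel \cite[Theorem 3.1]{BH1})} An
eternal solution of $({\rm E}_0)$ lying between two translates of
$U(x\cdot e-c_0t)$ is itself such a translate.
\end{enumerate}
\end{lemma}

Apply (a) from time $-s$ and let $s\to\infty$. For a bounded
supersolution $w$ of $({\rm E}_\beta)$ on $\{t\le0\}$, this gives
\begin{equation}\label{contact}
w\geq\sigma>h_0(\beta)\ \text{ on }\{x\cdot e\le\lambda t\},\quad
\lambda<c(\beta)\quad\Longrightarrow\quad w\geq h_+(\beta).
\end{equation}
We use \eqref{contact} to prove that $u>\sigma$ in a region, where
$h_0(\beta)<\sigma<h_+(\beta)$. Consider a sequence of first points of the
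region at which $u=\sigma$. Suppose that $v\le\beta+o(1)$ at bounded
distance from them, and that the boundary of the region is asymptotically
flat there, with outward speed $\lambda<c(\beta)$. Then a limit at these
points contradicts \eqref{contact}. No condition on the speed is needed
if their distance to the boundary tends to infinity. We call this the
\emph{contact argument}.

In Lemmas \ref{lem:cone} and \ref{lem:thick}, $(u,v)$ is any solution of
the first equation of $({\rm FHN}^\ep)$ that obeys the bounds of Remark
\ref{rem:bounds}.

\begin{lemma}[Growth of a nucleus]\label{lem:cone}
Let $h_0(\beta)<\sigma<\sigma'<h_+(\beta)$ and $0<\lambda<c(\beta)$. There
is $R$ with the following property. If $u(\cdot,0)\geq\sigma'$ on $B_{2R}$,
and $v\le\beta$ for $|x|\le2R+\lambda t$, $0\le t\le t'$, then $u>\sigma$
for $|x|\le R+\lambda t$, $0\le t\le t'$.
\end{lemma}

\begin{proof}
Otherwise take first contact points with $R\to\infty$. If their times are
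unbounded, the contact argument applies. If they are bounded, the limit
is at least $\sigma'$ on $\R^N$ at its initial time, hence at all later
times. This is again a contradiction.
\end{proof}

The next lemma says that a disturbance which travels almost as fast as
the front must lead to invasion.

\begin{lemma}[One-sided rigidity]\label{lem:liou}
There is $\lambda_0\in(0,c_0)$ with the following property. Let $w$ be a
bounded eternal solution of $({\rm E}_0)$ with $w\le\sigma_-=w(0,0)$ on
$\{t\le0,\ x\cdot e\geq\lambda_0t\}$. Then $w\to1$ locally uniformly as
$t\to\infty$.
\end{lemma}

\begin{proof}
Bounded eternal solutions take values in $[0,1]$. By Lemma
\ref{lem:quote}(b), convergence to $1$ is an open property for locally
uniform convergence. By compactness, it is therefore enough to prove the
statement with $c_0$ in place of $\lambda_0$.

Put $y=x\cdot e-c_0t$. The mirror image of Lemma \ref{lem:quote}(a),
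applied from time $-s\to-\infty$, gives $w\le U(y-\xi)$ for some $\xi$.
Take the least such $\xi$, which exists because $w(0,0)>0$. Suppose that
$U(y-\xi)-w$ has a positive infimum on a large slab $|y|\le R$. Then
$w\le U(y-\xi')$ on the slab for $\xi'$ slightly less than $\xi$. Wherever
this inequality fails outside the slab, its two sides are both near $0$
or both near $1$, and there $f'<0$. By the maximum principle it holds
everywhere, which contradicts the choice of $\xi$.

The infimum is thus zero. By the strong maximum principle, some
translates of $w$ converge to a planar front for $t\le0$. Hence
$w\geq\sigma_+$ on arbitrarily large balls, and Lemma \ref{lem:quote}(b)
applies.
\end{proof}

\begin{lemma}[Bounded thickness]\label{lem:thick}
There are $\delta_0,L>0$ such that the following holds with
$\cK:=\{\sqrt{|x|^2+L^2}\le-\lambda_0t\}$. Let $h\geq1/\delta_0$, and let
$|v|\le\delta_0$ for $|x|,|t|\le3h$. If $u(0,0)\le\sigma_+$ and
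$u<\sigma_-$ on $\cK\cap\{-2h\le t\le-h\}$, then $u<\sigma_-$ on
$\cK\cap\{t\geq-2h\}$.
\end{lemma}

\begin{proof}
Otherwise, let $\delta_0\to0$ and $L\to\infty$, and let $(x_k,t_k)\in\cK$
be first points after time $-h$ at which $u=\sigma_-$. Seen from these
points, $\cK$ contains in the limit a set $\{q\cdot x\le-\lambda_0t\}$ with
$|q|\le1$. So Lemma \ref{lem:liou} applies to the limit of $u$. Fix
$\lambda\in(\lambda_0,c_0)$ and a small $\beta>0$ with $c(\beta)>\lambda$.
At a time $t_k+\cO(1)$, the hypothesis of Lemma \ref{lem:cone} holds
around $x_k$ with $\sigma=\sigma_+$. Since $|x_k|\le\lambda_0|t_k|$ and
$|t_k|\geq L/\lambda_0\to\infty$, the resulting cone contains $(0,0)$.
Hence $u(0,0)>\sigma_+$, a contradiction.
\end{proof}

\subsection{Estimates away from the layers}

Where $f'<0$, an energy estimate takes the place of comparison.

\begin{lemma}[Damping]\label{lem:damp}
Let $m(x,t)\geq m_1>0$ be bounded, and let $(\phi,\psi)$ be a bounded
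solution of
\[
\phi_t=\Delta\phi-m\phi-\psi+F,\qquad\psi_t=\ep(\phi-\gamma\psi)
\]
for $t\geq0$. There are $\mu,C>0$, depending only on $m_1,\gamma,N$, such
that for small $\ep$
\begin{multline*}
(|\phi|+|\psi|)(x,t)\le C\sup_{x'}e^{-\mu|x-x'|}\Big\{
e^{-\mu t}|\phi(x',0)|\\
+e^{-\mu\ep t}\big(\sqrt\ep|\phi|+|\psi|\big)(x',0)
+\sup_{0\le s\le t}e^{-\mu\ep(t-s)}|F(x',s)|\Big\}.
\end{multline*}
\end{lemma}

\begin{proof}
Let $E(x,t)$ be the supremum on the right without its first term. Put
$\vartheta(x')=\exp(-3\mu\sqrt{1+|x'-x|^2})$ and
$I=\int\vartheta(\ep\phi^2+\psi^2)\,dx'$. The coupling terms cancel in
$I'$. For small $\mu$ we get $I'\le-\ep\gamma I+C\ep\int\vartheta F^2$,
and so $I\le CE^2$. Next,
\[
|\phi(t)|\le e^{-m_1t}e^{t\Delta}|\phi(0)|
+\int_0^te^{-m_1s}e^{s\Delta}(|\psi|+|F|)(t-s)\,ds .
\]
Let $n=\sup|\psi|/E$ over a finite time interval; it is finite by
Gronwall's lemma. We estimate $\psi$ by $nE$ for $s\le s_0$, and by means
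of $I$ for $s\geq s_0$. The integral is then at most $(Cs_0n+C_{s_0})E$.
The equation for $\psi$ now gives $n\le Cs_0n+C_{s_0}$. Taking $s_0$ small
bounds $n$, and the lemma follows.
\end{proof}

Let $\tilde V'=h_+(\tilde V)-\gamma\tilde V$ with
$0\le\tilde V\le v_M-\delta$. Suppose that $u\geq u_M$ on
$B_R(x)\times[s,t]$. We apply the lemma to the difference of $Z$ and
$(h_+(\tilde V),\tilde V)(\ep(\cdot-s))$. On the ball, $-m$ is a difference
quotient of $f$ and $F=\cO(\ep)$. Outside the ball we take $m=1$, and $F$
is bounded. We obtain, with constants depending on $\delta$,
\begin{equation}\label{outer}
|v(x,t)-\tilde V(\ep(t-s))|\le
C\Big(\sup_{B_R(x)}|v(\cdot,s)-\tilde V(0)|+\sqrt\ep+e^{-\mu R}\Big).
\end{equation}
The same holds if $u\le u_m$ on the cylinder and
$\tilde V'=h_-(\tilde V)-\gamma\tilde V$ with $\tilde V(0)\in[0,v_M]$. In that
case $\tilde V$ stays in $[0,v_M]$, and the constants depend only on
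$a,\gamma,N$.

\subsection{The continuation argument and the profile of the front}
\label{ss:front}

Uchiyama \cite{U} proved that propagating radial solutions of
$({\rm E}_0)$ with compactly supported data in $[0,1]$ approach,
uniformly, a translate of $U(|x|-c_0t+\frac{N-1}{c_0}\ln t)$. By
\eqref{ignite} and comparison, $\bar u$ lies between two such translates,
up to $o(1)$. Lemma \ref{lem:quote}(c) then identifies its limits, as in
\cite{AM}. Thus, for large $t$, the set $\{\bar u=u_I\}$ is a radial graph
$|x|=\bar\rho(\omega,t)$ of bounded oscillation, and
\begin{equation}\label{nagumo}
\bar u-U,\quad\nabla\bar u-U'\omega,\quad\bar u_t+c_0U'\ \longrightarrow0
\quad\text{uniformly as }t\to\infty,
\end{equation}
where $U,U'$ are evaluated at $|x|-\bar\rho$. If $u_0$ is supported in
$B_{R_0}$, the reflection argument of Jones \cite{J1} gives
$e\cdot\nabla\bar u\le0$ wherever $x\cdot e\geq R_0$. Hence
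\begin{equation}\label{jones}
|\Omega\bar u|\le C|\nabla\bar u| .
\end{equation}

The parameters below are chosen in the order
\[
\eta_0,\quad T,\quad\kappa,\quad\nu,\quad\eta,\quad t_0\geq\eta^{-2},\quad
K,\quad\ep_0 ,
\]
the Greek ones small and the others large. We put $d=\ell-\eta_0$. Until
subsection \ref{ss:ii}, constants $C$ are independent of
$\eta,t_0,K,\ep$. All statements hold for $\ep$ small, uniformly in the
time $t^*$ introduced below.

Let $\chi(x,t)=\chi_0(|x|/c_0t)$, where $\chi_0:\R\to[0,1]$ is smooth,
equals $1$ on $[1/2,2]$ and vanishes outside $[1/4,4]$. Given a $C^1$
function $\rho(\omega,t)$ with $u(\rho\omega,t)=u_I$, we set
\[
z=|x|-\chi\rho-(1-\chi)c_0t .
\]
We consider the following conditions on an interval $[t_0,t^*]$.
\begin{enumerate}
\item[(H1)] $|\rho_t-c_0|+|\rho/t-c_0|+|\nabla_\omega\rho|/t\le\eta$, and
for $|z|\le1/\eta$,
\[
|u-U(z)|+|u_r-U'(z)|+|u_t+c_0U'(z)|\le\eta .
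\]
\item[(H2)] $u\le\sigma_-$ for $z\geq\Lambda$, and $u\geq\sigma_+$ for
$-d/\ep\le z\le-\Lambda$.
\item[(H3)] $|\Omega u|\le Ke^{-\kappa z}$ on $\R^N$.
\item[(H4)] $u\le\sigma_-$ if $\ep z\le-\ell-\eta_0$ and $\ep t\geq T$.
\end{enumerate}
By (H1), $|z_t+c_0|+|\nabla z-\omega|\le C\eta$ everywhere. Using
\eqref{nagumo}, we choose $t_0$ so that, for $t\geq t_0$, $\bar u$
satisfies (H1) with $\eta/2$ and (H2) with a uniform margin. Note that
$Z\to(\bar u,0)$ uniformly on bounded time intervals as $\ep\to0$. We
shall show that if (H1)--(H4) hold on $[t_0,t^*]$, then they hold there
strictly.

\begin{lemma}[Profile of the front]\label{lem:front}
Assume {\rm (H1)--(H3)}. Then
\begin{equation}\label{ahead}
|Z|+|\nabla Z|+|u_t|+|\nabla u_t|+\ep^{-1}|v_t|\le Ce^{-2\kappa z_+}.
\end{equation}
The left-hand sides in {\rm (H1)} tend to $0$ as $\ep\to0$ and
$t\to\infty$, $t\le t^*$. Moreover {\rm (H1)} and {\rm (H2)} hold
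strictly.
\end{lemma}

\begin{proof}
The support of $u_0$, and every point at which $u$ has exceeded
$\sigma_-$ before time $t$, lie in $\{z(\cdot,t)\le C\}$. This follows from
(H2) and from the description of $\bar u$. We apply Lemma \ref{lem:damp}
to $Z$, with $m=-f(u)/u$ and $F=0$ where $u\le\sigma_-$, and with $m=1$
elsewhere. Together with parabolic estimates, this gives \eqref{ahead}
for small $\kappa$. Integrating in time, we also get
$|v|\le C\ep(t_0+z_-)$.

Let $w$ be a limit at points where $z=0$. By the last bound, $w$ solves
$({\rm E}_0)$. By (H3) it depends only on $t$ and on $y=x\cdot e$, where
$e=\lim x_k/|x_k|$. By (H2) there is a function $\xi(t)$ such that, for
$t\le0$, we have $w\le\sigma_-$ if $y\geq\xi(t)+\Lambda$ and
$w\geq\sigma_+$ if $y\le\xi(t)-\Lambda$. Lemma \ref{lem:quote}(a) and its
mirror image, applied from time $-s$, place $w$ between the functions
\[
U\big(y-\xi(-s)-c_0(t+s)\pm C\big)\mp Ce^{-(t+s)/C}.
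\]
Since $w(0,0)=u_I$, the quantity $\xi(-s)+c_0s$ stays bounded. Letting
$s\to\infty$ and using Lemma \ref{lem:quote}(c), we find $w=U(y-c_0t)$. As
$\rho_t=-u_t/u_r$ and $\Omega\rho=-\Omega u/u_r$ on $\{z=0\}$, the second
assertion follows. For bounded times we use the convergence to $\bar u$.
Hence (H1) is strict.

We record a consequence. Start \eqref{outer} at the time when
$z(x,\cdot)=-2R-\Lambda$, where $R\to\infty$ and $\ep R\to0$. Since
$|v_t|\le C\ep$, we obtain
\begin{equation}\label{age}
v(x,t)=V(-\ep z/c_0)+o(1)\quad\text{as }\ep\to0,
\end{equation}
provided that $-\ep z/c_0$ stays in a compact subset of $[0,A_M)$, and that
$u\geq u_M$ on the part of $B_R(x)\times[t_0,t-o(1/\ep)]$ where
$z\le-\Lambda$. In particular \eqref{age} holds for $-d/\ep\le z\le0$.

Finally, suppose that equality holds in (H2) at points $X_k$, with
$\ep_k\to0$. Then $t_k\to\infty$. By \eqref{ahead} and the profile just
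found, $z(X_k)\to-\infty$. Near $X_k$ we have $v\le\beta+o(1)$ with
$\beta=V(d/c_0)<v^*$. Seen from $X_k$, the region $\{z\geq-d/\ep\}$ contains
in the limit a half-space of outward speed $-c_0<c(\beta)$. This
contradicts \eqref{contact}.
\end{proof}

\subsection{Generation of the back}

\begin{lemma}\label{lem:birth}
There is $T$, depending only on $\eta_0,a,\gamma$, such that
{\rm (H1)--(H3)} imply that {\rm (H4)} holds strictly for
$\ep t\le T+1$, $t\le t^*$. At time $T/\ep$, in the region of {\rm (H4)},
$v$ is uniformly $o(1)$-close to a continuous function of $\ep|x|$ with
values in $[0,v_M]$.
\end{lemma}

\begin{proof}
We use the variables $(y,s)=(\ep|x|,\ep t)$. By Lemma \ref{lem:front},
$\ep z=y-c_0s+o(1)$ for bounded $s$. Define $A(y)$ by
\[
A'=\frac1{|c(V(A))|}-\frac1{c_0},\qquad A(0)=A_M .
\]
The right-hand side is negative on $(A_*,A_M]$, and it is smooth near its
zero $A_*$. Hence $A'(0)<0$ and $A$ decreases to $A_*$. Put
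$\tau(y)=y/c_0+A(y)$ and $\beta(y)=V(A(y))$, so that
$\tau'=1/|c(\beta)|$. We choose $T>A_M+1$ so that $s>\tau(y)$ whenever
$s\geq T$ and $y-c_0s\le-\ell-\eta_0$. We may assume $\ep t^*\geq T$, and we
work with $s\le\min(T+1,\ep t^*)$.

\emph{Step 1: before the curve $s=\tau(y)$.} Fix a small $\delta>0$. We
claim that $u>u_M$ on $\{z\le-\Lambda,\ s\le\tau(y)-\delta\}$. A first
contact has $z<-d/\ep$ by (H2). Near it, \eqref{age} gives
$v\le V(A(y)-\delta)+o(1)$. The region contains in the limit a half-space
of outward speed $c(\beta(y))<c(V(A(y)-\delta))$. So the contact argument
proves the claim. Since $\delta$ is arbitrary and $|v_t|\le C\ep$,
\begin{equation}\label{oncurve}
|v-\beta(y)|\le C|s-\tau(y)|+o(1)
\end{equation}
for all $y$ such that $\tau(y)$ lies in the range considered.

\emph{Step 2: nucleation.} We claim that, for each $R$, there are balls
of radius $R$ in the variable $x$ on which $u<0$, with centers
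$(y,s)\to(0,A_M)$ as $\ep\to0$. It is enough to prove this along a
subsequence of any sequence $\ep\to0$.

Consider the box $Q=\{y\le\delta^2,\ 0\le s-A_M\le\delta\}$. Let $\mathbb E$
denote the average against a smooth probability density in the variable
$\ep x$, supported in $\{y\le\delta^2\}$. For small $\delta$ and then small
$\ep$, one of the following occurs in $Q$:
\[
\text{(A)}\ \ u<h_-(v_M)\text{ at some point},\qquad
\text{(B)}\ \ \mathbb Eu\le u_M-g_M/2\text{ at some time}.
\]
Indeed, otherwise $f(u)\le v_M$ in $Q$, and \eqref{gamma} and
\eqref{oncurve} give
$\mathbb Ev\geq v_M-C\delta^2+(s-A_M)g_M/4$. Then
$\partial_t\mathbb Eu\le-\delta/C$ during a time $\delta/2\ep$, which is
impossible because $u$ is bounded.

Now let $\delta\to0$ slowly as $\ep\to0$. Limits at points of $Q$ are
bounded eternal solutions of $({\rm E}_{v_M})$. Thus
$h_-(v_M)\le w\le u_M$ and $w_t\le\Delta w$. In case (A), the strong
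maximum principle gives a limit $w\equiv h_-(v_M)<0$. In case (B), for any
fixed $S$ we have $\mathbb E\,e^{S\Delta}u=\mathbb Eu+o(1)$. So there is a
limit with $(e^{S\Delta}w(\cdot,0))(0)\le u_M-g_M/2$. The gradient bound for
the heat semigroup gives $w(\cdot,S)\le u_M-g_M/4$ on a ball of radius
$\sqrt S/C$. Choose $\beta\in(v^*,v_M)$ with $h_0(\beta)>u_M-g_M/4$, and
then $S$ large. The mirror image of Lemma \ref{lem:quote}(b) shows that
$\limsup_{t\to\infty}w\le h_-(\beta)<0$ locally uniformly. The claim holds
in both cases.

\emph{Step 3: after the curve.} Put $\delta(y)=\delta e^{L_1\sqrt y}$. We
claim that $u<\sigma_-$ on $\{s\geq\tau(y)+\delta(y)\}$, if $L_1$ is large
and then $\delta$ is small. By \eqref{oncurve}, $v\geq v^*$ in a fixed
neighborhood of $(0,A_M)$. Step 2 and the mirror image of Lemma
\ref{lem:cone} therefore prove the claim near the tip $(0,A_M+\delta)$.

Consider first contact points converging to some other point $(y,s)$. If
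this point is interior, then \eqref{outer} and \eqref{oncurve} give
$v\geq-C\delta(y)-o(1)$, and $-C\delta(y)>f(\sigma_-)$. So the contact
argument applies. If it lies on the boundary, then $y>0$ and
$v\geq\beta(y)-C\delta(y)-o(1)$. We have $|c'(v)|\le C(v_M-v)^{-1/2}$ on
$[v^*/2,v_M)$, and $v_M-\beta(y)\geq y/C$. Hence
\[
\frac1{|c(\beta(y)-C\delta(y))|}\le\tau'(y)+\frac{C\delta(y)}{\sqrt y}
<\tau'(y)+\delta'(y)
\]
for large $L_1$. The boundary thus moves more slowly than the lower phase
invades, and the contact argument applies again.

This proves the first assertion of the lemma. The second follows from
\eqref{outer} and \eqref{oncurve} on letting $\delta\to0$.
\end{proof}

\subsection{Thickness and persistence of the back}\label{ss:back}

At this stage we do not know that the back is nearly flat on the scale of
its thickness; it might have corners. Its limits are nevertheless
monotone in time, and this is all that we need. The sliding argument
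below follows Berestycki and Hamel \cite{BH2}.

\begin{lemma}\label{lem:back}
Assume {\rm (H1)--(H4)}. Let $X=(x,t)$ satisfy $T/\ep\le t\le t^*$ and
$|\ep z(X)+\ell|\le2\eta_0$.
\begin{enumerate}
\item[{\rm (a)}] We have $|v(X)-v^*|\le C\eta_0$. If $u(X)\geq\sigma_-$,
then $u>\sigma_+$ on $(X+\cK)\cap\{z\le-\Lambda\}$.
\item[{\rm (b)}] If $u(X)$ lies in a given compact subset of
$(\sigma_-,\sigma_+)$, then $u_t(X)<0$, uniformly in $X$ and $\ep$.
\end{enumerate}
Moreover {\rm (H4)} holds strictly, and for some $\mu_1>0$,
\begin{equation}\label{behind}
|Z|+|\nabla Z|+|Z_t|+|\nabla u_t|\le Ce^{\mu_1\ep z}\quad\text{for }z\le0 .
\end{equation}
\end{lemma}

\begin{proof}
(a) We prove this in the larger range $\ep t\geq T-1$,
$|\ep z+\ell|\le3\eta_0$. Take $h=8\eta_0/((c_0-\lambda_0)\ep)$. By
\eqref{age} and the bound $|v_t|\le C\ep$, we have $|\hat v|\le C\eta_0$ in
the box of size $3h$ around $X$. This $C$ does not depend on $\eta_0$ or
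$T$, and we require $C\eta_0\le\delta_0$. At a point of $X+\cK$ of time
$t-s$ we have $z\geq z(X)+(c_0-\lambda_0)s/2$. This is at least $-d/\ep$ if
$s\geq h$. So the strict form of (H2) proves (a) for $s\geq h$. Lemma
\ref{lem:thick}, applied to $(\hat u,\hat v)$, proves it for $s\le h$.

(b) Let $w$ be a limit of $\hat u$ at such points. It solves an autonomous
equation. By (a), for $t\le0$,
\begin{equation}\label{jump}
w(x,t)<\sigma_+\quad\Longrightarrow\quad w(x,t-h)\le\sigma_-
\ \text{ for all }h\geq L/\lambda_0 .
\end{equation}
Put $w_h=w(x,t)-w(x,t-h)$. Let $h\geq L/\lambda_0$. Where $w_h<0$, the two
values of $w$ are both at most $\sigma_-$ or both at least $\sigma_+$.
Since $f'\le-m_0$ there, the maximum principle gives $w_h\geq0$ for
$t\le0$.

Let $h_*\geq0$ be the least number such that $w_h\geq0$ for all
$h\geq h_*$, and suppose that $h_*>0$. Then $w_{h_*}$ has a positive
infimum on $\{w\in J,\ t\le0\}$. Otherwise, by the strong maximum
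principle, a limit of translates of $w$ would be periodic for $t\le0$ and
would take a value in $J$ at the origin, against \eqref{jump}. So for $h$
near $h_*$ we have $w_h>0$ on this set. Where $w_h<0$, the two values of
$w$ are close to each other and one lies outside $J$. Hence $f'$ is
uniformly negative between them, and again $w_h\geq0$.

Therefore $h_*=0$ and $w_t\geq0$. By \eqref{jump}, $w$ is not stationary,
so $w_t(0,0)>0$ by the strong maximum principle. This proves (b).

Now suppose that equality holds in (H4) at points $X_k$. By Lemma
\ref{lem:birth}, $\ep t_k\geq T+1$. Assume first that
$\ep z(X_k)\to-\ell-\eta_0$. By (a), formula \eqref{age} is valid at
bounded distance from $X_k$, so that $v\to\beta=V(A_*+\eta_0/c_0)>v^*$
there. The boundary of the region in (H4) has speed $c_0+o(1)$, and
$c_0<|c(\beta)|$. This contradicts the mirror image of \eqref{contact}.

In the remaining case $X_k$ is far from that boundary. A vertical line
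enters the region either at time $T/\ep$, where Lemma \ref{lem:birth}
describes $v$, or at a point where $|v-v^*|\le C\eta_0$. By
\eqref{outer}, $v\geq-C\eta_0>f(\sigma_-)$ near $X_k$, if $\eta_0$ is small.
Again the contact argument applies.

Finally, if $-\ep z$ is large at a point, then $u\le\sigma_-$ on the
backward cylinder of radius and height $|z|/C$ below it. Lemma
\ref{lem:damp} and parabolic estimates give \eqref{behind}; the bound for
$\nabla v$ follows by integrating in time.
\end{proof}

\subsection{The linearized system}\label{ss:lin}

In this subsection we assume (H1)--(H4). Let $p=2N+2$. We denote by
$[F](x,t)$ the $L^p$ norm of $F$ on $B_1(x)\times(t-1,t)$, where $F$ is
extended by zero before the initial time. A positive function $B(x,t)$ is
called \emph{$\nu$-tame} if $\ln B$ is $\nu$-Lipschitz. We consider bounded
solutions of
\begin{equation}\label{lin}
\phi_t=\Delta\phi+f'(u)\phi-\psi+F,\qquad
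\psi_t=\ep(\phi-\gamma\psi)+G .
\end{equation}
All weighted suprema below are finite, by Gronwall's lemma, because
$t^*<\infty$.

\begin{lemma}[The front controls the back]\label{lem:iss}
Let $t_1=(T+1)/\ep$ and let $B$ be $\nu\ep$-tame. Suppose that a solution
of \eqref{lin} on $[t_1,t^*]$ satisfies
\[
|\phi|+|\psi|\le B\ \text{ at }t_1,\qquad[F]+[G]\le B,\qquad
|\phi|\le B\ \text{ for }|z|\le\Lambda .
\]
Then $|\phi|\le\ep^{-3}B$ everywhere.
\end{lemma}

\begin{proof}
\emph{Step 1: reductions.} After mollifying, we may assume
$|B_t|+|\nabla B|+|\Delta B|\le C\nu\ep B$. A cut-off in time on
$[t_1,t_1+1]$ moves the initial data into $F$ and $G$. So we may also
assume that $\phi,\psi,F,G$ vanish for $t\le t_1$. Write
$\mathcal Rg=\int^te^{-\ep\gamma(t-s)}g(s)\,ds$, and solve
\[
\phi^0_t=\Delta\phi^0-\phi^0+F-\mathcal RG
\]
with zero data. Since $p>N+2$, we have $|\phi^0|\le CB/\ep$. Subtracting
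$(\phi^0,\mathcal R(G+\ep\phi^0))$ leaves a solution with $G=0$ and
$|F|\le CB/\ep$. It is therefore enough to show that, if $G=0$ and
$|F|\le B$, then $\ep|\phi|/B$ stays bounded as $\ep\to0$.

Let $\cB=\{u\in J,\ z\le-d/\ep,\ T/\ep\le t\le t^*\}$. By (H4), Lemma
\ref{lem:back} applies at the points of this compact set. Thus $u_t<0$ on
$\cB$, and each vertical line meets $\cB$ in a set of diameter at most
$L/\lambda_0$. Let $n$ be the least number such that
\[
|\phi|\le n\ep^{-1}B|u_t|\quad\text{on }\cB .
\]

\emph{Step 2: bounds in terms of $n$.} Put $m=-f'(u)$ where $u\notin J$,
and $m=m_0+\max_J|f'|$ where $u\in J$. Let $\varsigma(x,t)$ be the distance
from $x$ to the set of points $x'$ such that $(x',t')\in\cB$ for some
$t'\le t$. Let $\phi^1$ solve
\[
\phi^1_t=\Delta\phi^1-m\phi^1+(m+f'(u))\phi\,\mathbf 1_{\cB}
\]
with zero data, and put $\psi^1=\ep\mathcal R\phi^1$. The Green function of
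$\partial_t-\Delta+m$ is at most $e^{-m_0t}$ times the heat kernel. So
$|\phi^1|\le CnB/\ep$. Vertical lines spend a bounded time in $\cB$, and
Fubini's theorem gives $|\psi^1|\le CnBe^{-\varsigma/C}$. By (H2), the pair
$(\phi-\phi^1,\psi-\psi^1)$ solves the system of Lemma \ref{lem:damp} with
forcing $\cO(B)-\psi^1$. Hence
\begin{equation}\label{step2}
|\phi|\le CB(1+n/\ep),\qquad|\psi|\le CB(1+ne^{-\varsigma/C}).
\end{equation}

\emph{Step 3: $n$ is bounded.} Suppose that $n\to\infty$ along a sequence
$\ep\to0$. Divide $(\phi,\psi)$ by $\pm n$, and put
\[
\Gamma=-\ep^{-1}Bu_t-\phi,\qquad\Xi=\ep^{-1}Bv_t+\psi .
\]
For a suitable choice of sign, $\Gamma\geq0$ on $\cB$ and $\Gamma(X)=0$ at
some $X\in\cB$. Normalize $B(X)=1$. Consider a backward cylinder below $X$
of radius and height $1/C\ep$, which does not meet $\{|z|\le\Lambda\}$. There
$\ep\Gamma$ and $\Xi$ are bounded, by \eqref{step2}. Since $Z_t$ solves the
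homogeneous system \eqref{lin}, we have in this cylinder
\begin{equation}\label{gap}
\Gamma_t=\Delta\Gamma+f'(u)\Gamma+\Xi+\cO(\nu)+o(1),\qquad
\Xi_t=-\ep\Gamma+\cO(\ep).
\end{equation}
As $(m+f'(u))\Gamma\geq0$, it follows that
\begin{equation}\label{gap2}
\Gamma_t-\Delta\Gamma+m\Gamma\geq\Xi-C\nu-o(1).
\end{equation}
Hence $\Gamma\geq-C$ at bounded distance from $X$. A limit of
$\ep\Gamma(X+\cdot)$ is thus a nonnegative solution of a homogeneous linear
parabolic equation, and it vanishes at the origin. So it vanishes for
$t\le0$. By \eqref{gap}, $\Xi_t(X+\cdot)\to0$ locally uniformly for
$t\le0$.

Fix $x$ and take $s$ large. The point $X+(x,-s)$ lies deep inside
$X+\cK$. By Lemma \ref{lem:back}(a), at this point $\varsigma\geq s/C$ and
$\ep^{-1}v_t=u-\gamma v\geq g_M$. By \eqref{step2}, we have there
$\Xi\geq g_M-Ce^{-s/C}-o(1)$. Since $s$ is arbitrary and $\Xi_t\to0$, we get
$\Xi(X+\cdot)\geq g_M-o(1)$ locally uniformly for $t\le0$. Choose $\nu$
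with $C\nu\le g_M/2$. The right-hand side of \eqref{gap2} is then bounded,
and it is at least $g_M/3$ on backward cylinders below $X$ whose size
tends to infinity. As $m$ lies between two positive constants, this forces
$\Gamma(X)>0$, a contradiction.
\end{proof}

At the front we must remove the neutral mode. In $L^\infty(\R)$, the
operator $\partial_z^2+c_0\partial_z+f'(U)$ has the simple eigenvalue $0$,
with eigenfunction $U'$. The rest of its spectrum lies in a half-plane
$\operatorname{Re}\lambda\le-\mu<0$ \cite{Sa}. Let
$\varrho\in C_c^\infty(\R)$ be close in $L^1$ to the adjoint eigenfunction,
both normalized by $-c_0\int U'\varrho=1$. Then
\[
\mathcal Ag=g''+c_0g'+f'(U)g+c_0U'\int g\varrho
\]
generates an exponentially decaying semigroup, since the eigenvalue $0$
has been moved to $-1$. We define
\[
\av\phi(\omega,t)=\int\phi\big((\rho+y)\omega,t\big)\varrho(y)\,dy,
\]
and we consider the system
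\begin{equation}\label{mod}
\begin{cases}
\phi_t=\Delta\phi+f'(u)\phi-\psi-\chi\av\phi u_t+F\\
\psi_t=\ep(\phi-\gamma\psi)-\chi\av\phi v_t+G .
\end{cases}
\end{equation}

\begin{lemma}[Stability modulo time shifts]\label{lem:mod}
Let $B$ be $\nu$-tame and let $\tilde B$ be $\nu\ep$-tame, with
$e^{-\kappa d/2\ep}\tilde B\le B\le2\tilde B$. Suppose that a solution of
\eqref{mod} on $[t_0,t^*]$ satisfies
\begin{gather*}
|\phi|+|\psi|\le Be^{-\kappa z}\ \text{ at }t_0,\qquad
|\phi|+|\psi|\le\ep^{-5}\tilde B\ \text{ for }\ep t\le T+1,\\
[F]+[G]\le\min(Be^{-\kappa z},\ep^{-5}\tilde B).
\end{gather*}
Then $|\phi|\le C\min(Be^{-\kappa z},\ep^{-8}\tilde B)$.
\end{lemma}

\begin{proof}
Put $P=Be^{-\kappa z}$ and $n=\sup|\phi|/P$. By tameness, \eqref{ahead}
and \eqref{behind}, we have for small $\nu$
\begin{equation}\label{feedback}
|\chi\av\phi|\,(|u_t|+\ep^{-1}|v_t|)\le
Cn\min(Pe^{-\kappa|z|/2},\tilde B).
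\end{equation}
Lemma \ref{lem:iss} therefore gives
\begin{equation}\label{rear}
|\phi|\le C\ep^{-3}(n+\ep^{-5})\tilde B .
\end{equation}
It remains to bound $n$ by a constant, for $\eta$ and then $\ep$ small.

If this fails, then $n\to\infty$ along a sequence with $\eta,\ep\to0$.
Divide the solution by $n$. The initial data and $[F],[G]$ become $o(P)$.
By \eqref{rear}, also $\phi=o(P)$ for $z\le-d/\ep$. Along vertical lines,
$P$ grows in time at a rate of at least $\kappa c_0/2-\nu>0$. So the second
equation of \eqref{mod} and \eqref{feedback} give $[\psi]=o(P)$.

Choose points $X$ with $|\phi(X)|\geq P(X)/2$. By Gronwall's lemma, their
times $t$ satisfy $t-t_0\to\infty$. A subsequence of
$\phi(X+\cdot)/P(X)$ converges for $t\le0$ to a function
$\phi_\infty\not\equiv0$ with $|\phi_\infty|\le e^{C\kappa(|x|+|t|)}$. If
$|z(X)|\to\infty$, then by (H2) and \eqref{feedback}, $|\phi_\infty|$ is a
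subsolution of $\partial_t-\Delta+m_0$. For small $\kappa$ this implies
$\phi_\infty\equiv0$. If $z(X)$ is bounded, then by (H1), in the moving
frame,
\[
\partial_t\phi_\infty=(\mathcal A+\Delta')\phi_\infty ,
\]
where $\Delta'$ is the Laplacian in the $N-1$ transverse variables. The two
operators commute, so the semigroup decays exponentially in
$L^\infty(\R^N)$. By perturbation it still does so with the weight
$e^{C\kappa|x|}$, at a rate independent of small $\kappa$. Again
$\phi_\infty\equiv0$, a contradiction.
\end{proof}

\subsection{Proof of (i) in Theorem \ref{th}}\label{ss:i}

Assume (H1)--(H4). It remains to improve (H3). We split a derivative of
$Z$ into a phase and a remainder, as in the stability theory of planar
and radial fronts \cite{Ka,Ro}. Here the phase multiplies $Z_t$, which is
an exact solution of the linearized system.

\emph{Step 1: preliminary bounds.} By \eqref{jones}, \eqref{ahead} and
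the convergence to $\bar u$, there is $K_0\geq1$, independent of $K$, such
that $|\Omega Z|\le K_0e^{-\kappa z}$ for $t\le K^p$. Put $K(t)=K_0$ for
$t\le K^p$ and $K(t)=K$ afterwards. Then
\begin{equation}\label{Kint}
\int_{t_0}^\infty K(t)^p\,t^{-2}dt\le K_0^p+1 .
\end{equation}
By \eqref{ahead}, $|\Omega Z|\le Ct$. Since $\Omega Z$ solves \eqref{lin}
with $F=G=0$, Lemma \ref{lem:iss} with $B=\ep^{-2}$ gives
$|\Omega u|\le\ep^{-5}$. We bound $\Omega v$ by integrating its equation,
and then apply parabolic estimates to $\Omega u$ and $\Omega u_t$. This
yields
\begin{equation}\label{drift}
|\nabla_\omega u_t|\le CK(t)\min(e^{-\kappa z},\ep^{-5}).
\end{equation}

\emph{Step 2: the phase.} Let $\cD$ be one of the fields $\Omega$ or
$\partial_i$. Let $\alpha(\omega,t)$ solve
\[
\alpha_t=(c_0t)^{-2}\Delta_\omega\alpha+\av{\cD u}-\av{u_t}\alpha,\qquad
\alpha(\cdot,t_0)=0 .
\]
Since $\av{u_t}\geq1/2$, the maximum principle gives $|\alpha|\le CK$. Put
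$(\phi,\psi)=\cD Z-\chi\alpha Z_t$. Then
\begin{equation}\label{heat}
\alpha_t=(c_0t)^{-2}\Delta_\omega\alpha+\av\phi ,
\end{equation}
and $(\phi,\psi)$ solves \eqref{mod} with
\begin{align*}
F={}&\chi\big(|x|^{-2}-(c_0t)^{-2}\big)u_t\,\Delta_\omega\alpha
+2\chi|x|^{-2}\nabla_\omega\alpha\cdot\nabla_\omega u_t\\
&+\alpha\big(2\nabla\chi\cdot\nabla u_t-(\chi_t-\Delta\chi)u_t\big),\\
G={}&-\big(\chi(c_0t)^{-2}\Delta_\omega\alpha+\chi_t\alpha\big)v_t .
\end{align*}
On the support of $\chi$ we have
$\big|(c_0t/|x|)^2-1\big|\le C(\eta+|z|/t)$, and $t\geq\eta^{-2}$. The
derivatives of $\chi$ are $\cO(1/t)$ and are supported where
$|z|\geq t/C$. Hence \eqref{ahead}, \eqref{behind} and \eqref{drift} give
\begin{equation}\label{FG}
\begin{gathered}
|F|+|G|\le C\min(e^{-\kappa z},\ep^{-5})\,H,\\
H:=t^{-2}\big(\eta|\nabla_\omega^2\alpha|+K(t)|\nabla_\omega\alpha|
+|\alpha|\big).
\end{gathered}
\end{equation}

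\emph{Step 3: the weights.} Identify $(\omega,t)$ with
$\xi=t\omega\in\R^N$, and set
\[
S_\lambda(\xi)=\Big(\int_{t_0\le|\xi'|\le t^*}
e^{-p\lambda|\xi-\xi'|}H(\xi')^p\,d\xi'\Big)^{1/p}.
\]
The map $\pi(x,t)=tx/\max(|x|,c_0t/4)$ is Lipschitz, and it equals $t\omega$
on the support of $\chi$. Let $\nu'=\nu/\operatorname{Lip}\pi$ and
\[
\tilde B=S_{\nu'\ep}\circ\pi+e^{-\nu\ep(t-t_0)},\qquad
B=S_{\nu'}\circ\pi+e^{-\nu(t-t_0)}+e^{-\kappa d/2\ep}\tilde B .
\]
These weights are admissible in Lemma \ref{lem:mod}. Near the support of
$\chi$ we have $[H]\le CS_{\nu'}\circ\pi$. At time $t_0$ we have
$|\cD Z|\le Ce^{-\kappa z}$, by \eqref{jones} and \eqref{ahead}. For
$\ep t\le T+1$ we have $|\phi|+|\psi|\le C/\ep$. So the lemma gives
\begin{equation}\label{phi}
|\phi|\le C\min(Be^{-\kappa z},\ep^{-8}\tilde B).
\end{equation}

Write
\[
\|g\|^p=\int_{t_0}^{t^*}\!\!\int_{\Sp}|g|^p\,t^{-2}\,d\omega\,dt
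=\int|g|^p|\xi|^{-N-1}d\xi .
\]
Using $|\xi|\le|\xi'|(1+|\xi-\xi'|)$, Fubini's theorem and $p=2N+2$, we
find $j=j(N)$ such that, for $0<\lambda\le1$,
\begin{equation}\label{S}
\|t^2S_\lambda\|+\sup_\xi\,(1+|\xi|)^{3/2}S_\lambda(\xi)
\le C\lambda^{-j}\|t^2H\| .
\end{equation}
The factor $e^{-\kappa d/2\ep}$ absorbs every power of $1/\ep$. Thus
\eqref{phi} and \eqref{S} imply
\begin{equation}\label{Y}
Y(t^*):=\|t^2\av\phi\|\le C\|t^2H\|+C_0 .
\end{equation}
Here and below, $C_0$ may depend on $\eta,t_0$ but not on $K,\ep,t^*$.

\emph{Step 4: conclusion.} In the variable
$s=c_0^{-2}(1/t_0-1/t)\in[0,1)$, equation \eqref{heat} becomes
\[
\alpha_s=\Delta_\omega\alpha+c_0^2t^2\av\phi ,
\]
and $\|\cdot\|$ is a multiple of the $L^p$ norm in $(\omega,s)$. Maximal
$L^p$ regularity and the parabolic Sobolev embedding \cite{LSU}, with zero
initial data, give
\begin{equation}\label{maxreg}
\|\nabla_\omega^2\alpha\|+\|\alpha\|_{C^{3/2,3/4}_{\omega,s}}\le CY(t^*).
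\end{equation}
We insert this into \eqref{Y}. For small $\eta$, the term
$C\eta\|\nabla_\omega^2\alpha\|$ is absorbed by the left-hand side. Since
all the estimates hold with $t^*$ replaced by any earlier time $t'$, we get
\[
Y(t')^p\le C_0+C\int_{t_0}^{t'}K(t)^pY(t)^p\,t^{-2}dt .
\]
By Gronwall's lemma and \eqref{Kint}, $Y\le C_0$ and $\|t^2H\|\le C_0$. Now
\eqref{phi}, \eqref{S} and \eqref{maxreg} yield
\[
|\cD u|\le|\alpha||u_t|+|\phi|\le C_0e^{-\kappa z}.
\]
We choose $K=2\max(C_0,K_0,t_0)$. Then (H3) holds with $K/2$.

For small $\ep$, conditions (H1)--(H4) hold on a short interval after
$t_0$, by the convergence to $\bar u$. If they hold on $[t_0,t^*)$ with
$t^*<\infty$, then they hold at $t^*$, by continuity and Lemma
\ref{lem:birth}. They are then strict, by Lemmas \ref{lem:front} and
\ref{lem:back} and by the above. The implicit function theorem and the
decay \eqref{ahead} at infinity extend them beyond $t^*$. So they hold for
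all $t\geq t_0$. By (H1) and (H2), $\rho$ is the function defined in (i),
and $|\Omega\rho|=|\Omega u/u_r|\le CK$. This proves (i).

\subsection{Proof of (ii) and (iii) in Theorem \ref{th}}\label{ss:ii}

From now on $\ep$ is fixed, and constants may depend on it unless we say
otherwise. Let $\varpi(z)=\min(1,e^{-\kappa z})$. Where $\chi\neq1$, the
quantities in \eqref{ahead}, even after multiplication by $1+|x|$, are
$\cO(e^{-t/C}\varpi)$, by \eqref{ahead} and \eqref{behind}. So this region
contributes only negligible errors below.

\emph{Step 1: convergence to a pulse.} By \eqref{phi} and \eqref{S},
$\phi=\cO(t^{-3/2}\varpi)$. By \eqref{maxreg},
\begin{equation}\label{holder}
|\alpha(\omega,t)-\alpha(\omega,t')|\le C|1/t-1/t'|^{3/4}.
\end{equation}
Integrating the equations for $\cD v$ and $v_t$, we see that, up to an
exponentially small term,
\[
\psi(t)=\ep\int_{t_0}^te^{-\ep\gamma(t-t')}
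\Big(\phi(t')+\big((\chi\alpha)(t')-(\chi\alpha)(t)\big)u_t(t')\Big)dt' .
\]
Hence $\psi=\cO(t^{-3/2}\varpi)$. Interior $L^p$ estimates for \eqref{mod}
give the same bound for $\nabla\phi$. In particular, summing over the fields
$\Omega$,
\begin{equation}\label{lap}
\Delta_\omega u=\sum\Omega(\chi\alpha u_t+\phi)=\cO(\varpi).
\end{equation}

Let $\alpha_i$ be the phase of $\partial_iZ$, and put
$\alpha_r=\sum\omega_i\alpha_i$. Then
$Z_r=\alpha_rZ_t+\cO(t^{-3/2}\varpi)$. Similarly
$\Omega Z=\alpha Z_t+\cO(t^{-3/2}\varpi)$. Evaluating the first components at
$z=0$, we get
\[
\rho_t\alpha_r=-1+\cO(t^{-3/2}),\qquad
\Omega\rho=\alpha\rho_t+\cO(t^{-3/2}),
\]
and therefore
\begin{equation}\label{tw}
|Z_t+\rho_tZ_r|+|\Omega Z+(\Omega\rho)Z_r|=\cO(t^{-3/2}\varpi).
\end{equation}
By \eqref{holder}, $\nabla_\omega\rho$ converges uniformly as $t\to\infty$,
and $\rho_t=c+\cO(t^{-3/4})$ for some $c=c_\ep$. This $c$ does not depend on
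$\omega$, because $\nabla_\omega\rho$ is bounded. By Lemma \ref{lem:front},
$c_\ep\to c_0$ as $\ep\to0$.

Put $\tilde Z(y,\omega,t)=(\chi Z)((\rho+y)\omega,t)$, extended by zero for
$y\le-\rho$. Write $|g|_\varpi=\sup_y|g(y)|/\varpi(y)$. By \eqref{tw},
$|\tilde Z_t|_\varpi+|\nabla_\omega\tilde Z|_\varpi=\cO(t^{-3/2})$. So
$\tilde Z$ converges in this norm to a function $\Phi(y)$ that is
independent of $\omega$. Let $k=(N-1)/\rho$. We write $({\rm FHN}^\ep)$ in
polar coordinates and use \eqref{lap} and \eqref{tw}. This gives
\begin{equation}\label{ode}
\begin{cases}
\tilde u_{yy}+(\rho_t+k)\tilde u_y+f(\tilde u)-\tilde v
=\cO(t^{-3/2}\varpi)\\
\rho_t\tilde v_y+\ep(\tilde u-\gamma\tilde v)=\cO(t^{-3/2}\varpi).
\end{cases}
\end{equation}
Hence $(\Phi,c)$ solves the equations in \eqref{pulse}. We have
$\Phi_1(0)=u_I$, and $\Phi$ decays exponentially at $\pm\infty$ by
\eqref{ahead} and \eqref{behind}. So $(\Phi,c)$ is a travelling pulse.

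\emph{Step 2: nondegeneracy of the pulse.} For $W=(W_1,W_2)$, let
\[
\cL W=\big(W_1''+cW_1'+f'(\Phi_1)W_1-W_2,\ \
cW_2'+\ep(W_1-\gamma W_2)\big).
\]
Suppose that $|W|_\varpi<\infty$, $W_1(0)=0$ and $b\in\R$, and put
$E=\cL W+b\Phi'$. We claim that
\begin{equation}\label{nondeg}
|W|_\varpi+|W'|_\varpi\le C|E|_\varpi,\qquad|b|\le C_*|E|_\varpi,
\end{equation}
with $C_*$ independent of $\ep$.

The proofs in subsection \ref{ss:lin} use only the bounds of Remark
\ref{rem:bounds}, conditions (H1), (H2), (H4), estimate \eqref{ahead} and
Lemma \ref{lem:back}. These properties pass to the limit $\Phi(x-ct)$, with
$u\geq\sigma_+$ in Lemma \ref{lem:back}(a), which is all that was needed.
So Lemma \ref{lem:mod} holds for this solution on the line, with $z=x-ct$
and $\chi=1$.

Choose $\lambda$ so that $W^\sharp=W+\lambda\Phi'$ satisfies
$\int W_1^\sharp\varrho=b/c$. Since $\cL\Phi'=0$, the function
$W^\sharp(x-ct)$ solves \eqref{mod} with $(F,G)=-E$. Apply Lemma
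\ref{lem:mod} with $B=\tilde B=|E|_\varpi+Ce^{-\nu\ep t}$ and $C$ large, and
let $t\to\infty$. We obtain
\[
|W_1^\sharp(y)|\le C_*|E|_\varpi\min(e^{-\kappa y},\ep^{-8}).
\]
This bounds $b$. It also bounds $\lambda$, because $W_1(0)=0$. The two
equations $\cL W=E-b\Phi'$ then bound $W_2$ and $W'$. This proves
\eqref{nondeg}.

\emph{Step 3: the curvature-speed law.} For fixed $(\omega,t)$, take
$W=\tilde Z-\Phi$ and $b=\rho_t-c$. Both tend to $0$ as $t\to\infty$, and
$W_1(0)=0$. By \eqref{ode},
\[
\cL W+b\Phi'=-k(\Phi_1',0)-bW'-k(W_1',0)+\cO(W_1^2)+\cO(t^{-3/2}\varpi).
\]
For large $t$, estimate \eqref{nondeg} absorbs the terms on the right that
contain $W$. It follows that $|W|_\varpi+|W'|_\varpi+|b|=\cO(1/t)$, which
proves (ii).

Since $k=(N-1)/ct+\cO(t^{-7/4})$, we now have
\begin{equation}\label{last}
\cL(tW)+tb\,\Phi'=-\frac{N-1}{c}(\Phi_1',0)+\cO(t^{-1/2}\varpi).
\end{equation}
Apply \eqref{nondeg} to the difference of these identities at two points
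$(\omega,t)$ and $(\omega',t')$. We find that $tb$ converges, at the rate
$t^{-1/2}$, to a constant independent of $\omega$. We write this constant as
$-(N-1)D_\ep/c$.

Next, add $\frac{N-1}{c}\Phi'$ to both sides of \eqref{last}. The leading
term on the right becomes $\frac{N-1}{c}(0,\Phi_2')$. By \eqref{ahead},
$|\Phi_2'|_\varpi/\ep$ is bounded independently of $\ep$. The second
inequality in \eqref{nondeg} therefore gives $D_\ep=1+\cO(\ep)$.

We have shown that
\[
\rho_t=c-\frac{(N-1)D_\ep}{ct}+\cO(t^{-3/2})
=c-D_\ep\frac{N-1}{\rho}+\cO(t^{-3/2}).
\]
Integrating, we obtain
\[
\rho=ct-\frac{(N-1)D_\ep}{c}\ln t+\theta(\omega)+\cO(t^{-1/2}).
\]
The function $\theta$ is $C^1$, because $\nabla_\omega\rho$ converges
uniformly. Together with (ii), this proves (iii) and completes the proof of
Theorem \ref{th}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
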